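# Mazur's conjecture over dihedral fields at potentially supersingular primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime and $E/\mathbf Q$ an elliptic curve with potentially supersingular reduction at $p$ and without formal complex multiplication. We prove that $E$ has a finitely generated Mordell–Weil group over the cyclotomic $\mathbf Z_p$-extension of every ring class field of $p$-power degree over a real or imaginary quadratic field. The same holds for every cubic field whose discriminant satisfies one quadratic residue condition at $p$.

## Introduction

Let $p$ be an odd prime and $\mathbf Q_\infty$ the $\mathbf Z_p$-extension of $\mathbf Q$. Mazur's conjecture [Ma] predicts that $E(F\mathbf Q_\infty)$ is finitely generated for every elliptic curve $E$ over a number field $F$. If $E$ is defined over $\mathbf Q$ and $F/\mathbf Q$ is abelian, this follows from the theorems of Kato [Ka] and Rohrlich [Ro].

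We prove the conjecture for some families of non-abelian fields, including totally real ones, under hypotheses that are local at $p$. We do not obtain it in general. The method needs $E$ to have large local monodromy, and it only reaches self-dual Artin twists of small dimension.

### 0.1. A finiteness theorem for Artin twists

#### 0.1.1. Notation

Fix an elliptic curve $E/\mathbf Q$ and put $V=V_pE$. We assume throughout:

**(G)** *The Zariski closure of the image of $G_{\mathbf Q_p}$ in $\mathrm{GL}(V)$ contains $\mathrm{SL}(V)$.*

By [Se], this means that $E$ has potentially supersingular reduction at $p$ and that its formal group has no complex multiplication. It holds in the following cases (§3.3):

* $p\equiv 2 \pmod 3$, $E$ has no complex multiplication, and its Kodaira type at $p$ is II, IV, IV\* or II\*;
* $p=3$, $E$ has good reduction at $3$, and $a_3=\pm3$.

Let $L/\mathbf Q_p$ be finite, and let $M$ be an $L$-representation of $G_{\mathbf Q_p}$ with finite image, preserving a non-degenerate symmetric bilinear form $q$. Its $(\varphi,\Gamma)$-module $D(M)$ is a vector space over Fontaine's field $\mathscr E_L$. If $\sigma_{-1}\in\Gamma$ is the element of order $2$, then
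$$h_M(x,y)=q(\sigma_{-1}x,y)$$
is a hermitian form on $D(M)$. We say that $M$ is *anisotropic* if $h_M(x,x)\neq0$ for all $x\ne0$.

#### 0.1.2. The main theorem

**Theorem A.** *Let $k$ be a number field and $M$ a $k$-linear Artin representation of $G_{\mathbf Q}$ preserving a non-degenerate symmetric bilinear form. Suppose that $L\otimes_kM$ is anisotropic for every completion $L$ of $k$ above $p$. Then $(E(\overline{\mathbf Q})\otimes M)^{G_{\mathbf Q_\infty}}$ is finite-dimensional.*

#### 0.1.3. The steps of the proof

Put $W=V\otimes M$. Colmez [Co1] defines direct images of $(\varphi,\Gamma)$-modules under $p$-adic diffeomorphisms. Applied to the logarithm, this maps the local Iwasawa cohomology of $W$ into $D(V)\otimes D(M)$ (§2.1). The global classes span a totally isotropic subspace $Z$.

High in the tower, the dual exponential is approximated by the Hodge–Tate form $\xi\colon V\to\mathbf C_p$ (§2.3). New points in infinitely many layers therefore force $\xi\otimes1$ to be non-injective on $Z$, in a limiting sense. Hypothesis (G) lets us replace $\xi$ by a generic linear form on $V$ (§2.4). We obtain a singular pencil of linear maps, which contradicts anisotropy (§2.5).

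The idea that large local monodromy keeps Iwasawa classes out of the Bloch–Kato subspaces comes from the theory of universal norms [CG], [Be3]. The isotropy of global classes is used systematically in [MR].

### 0.2. Application to Mazur's conjecture

For a non-zero integer $d$, put $d'=d/p^{v_p(d)}$.

**Theorem B.** *The group $E(F\mathbf Q_\infty)$ is finitely generated in each of the following cases.*

1. *$F/\mathbf Q$ is Galois with group $P\rtimes\{\pm1\}$, where $P$ is an abelian $p$-group on which $-1$ acts by inversion.*
2. *$F$ is a cubic field of discriminant $d$, and $-3d'$ is not a square in $\mathbf Q_p$.*
3. *$F/\mathbf Q$ is Galois with group $P\rtimes\{\pm1\}$, where $P$ is any finite abelian group on which $-1$ acts by inversion, and $F^P=\mathbf Q(\sqrt d)$. Moreover, for every root of unity $\zeta\neq\pm1$ killed by the exponent of $P$, the element $d'(\zeta-\zeta^{-1})^2$ is not a square in $\mathbf Q_p(\zeta+\zeta^{-1})$.*

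Case 1 includes all ring class fields of $p$-power degree over a quadratic field, whatever their conductor. In case 2 one may take $p=5$, the curve $y^2=x^3+5x+5$, and the totally real cubic field of discriminant $229$.

**Remark.** For non-abelian $F$, the earlier results known to us require a global input. This may be the finiteness of a Selmer group [Ma], the non-vanishing of a $p$-adic $L$-function, or the vanishing of a $\mu$-invariant combined with Kida's formula [HM]. He and Yan [HY] recently proved the vanishing of analytic $\mu$-invariants at $p=3$. This should give another approach to cases 1 and 2 when $p=3$ and the reduction is good. At additive potentially supersingular primes, Forrás and Lei [FL] have developed a signed Iwasawa theory for CM curves, which (G) excludes.

## 1. Notation and preliminaries

### 1.1. Fontaine's rings

Fix a compatible system $(\zeta_{p^n})$ of primitive roots of unity. Put $K_n=\mathbf Q_p(\zeta_{p^n})$ and $\mathbf Q_n=\mathbf Q_\infty\cap\mathbf Q(\zeta_{p^n})$. Write $\Gamma=\{\sigma_a: a\in\mathbf Z_p^\times\}$ for the cyclotomic Galois group, $\Delta$ for its torsion subgroup, and $\gamma=\sigma_{\exp p}$. The logarithm $\log\colon\mathbf Z_p^\times\to p\mathbf Z_p$ is zero on roots of unity.

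Let $\widetilde{\mathbf A}^+\subset\widetilde{\mathbf A}$ be the Witt vectors of $\mathcal O_{\mathbf C_p^\flat}\subset\mathbf C_p^\flat$. Put $\widetilde{\mathbf B}=\widetilde{\mathbf A}[1/p]$, $T=[(\zeta_{p^n})_n]-1$ and $\theta_n=\theta\circ\varphi^{-n}$. Thus
$$\theta_n(1+T)=\zeta_{p^n},\qquad v_p(\theta_n([x]))=p^{-n}v^\flat(x).$$

For $c>0$, let $\mathscr B_c$ be the set of $\sum_{j\ge0}p^j[x_j]\in\widetilde{\mathbf A}$ with $v^\flat(x_j)\ge-c(j+1)$ for all $j$. It is an $\widetilde{\mathbf A}^+$-module stable under $G_{\mathbf Q_p}$ and $\varphi^{-1}$. The union of the $\mathscr B_c$ is the ring of overconvergent elements of $\widetilde{\mathbf A}$. If $p^n\ge2c$, then $\theta_n$ converges on $\mathscr B_c$, and
$$v_p(\theta_n(x))\ge (m-1)/2\qquad\text{for }x\in\mathscr B_c\cap p^m\widetilde{\mathbf A}.\tag{1}$$

### 1.2. $(\varphi,\Gamma)$-modules

Let $\mathscr E$ be the fraction field of the $p$-adic completion of $\mathbf Z_p((T))$, and let $\mathscr E_L=L\otimes_{\mathbf Q_p}\mathscr E$. The functor $D$ commutes with tensor products, and
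$$\widetilde{\mathbf B}\otimes_{\mathscr E}D(W)=\widetilde{\mathbf B}\otimes_{\mathbf Q_p}W.\tag{2}$$

In §§1–2, $M$ is as in §0.1.1, $W=V\otimes_{\mathbf Q_p}M$ and $D=D(W)$. We fix a stable lattice $W^\circ$ and put $D^\circ=D(W^\circ)$. By [CC1], every element of $D^\circ$ is congruent modulo any $p^m$ to an overconvergent one.

For $y\in (D^\circ)^{\psi=0}$ and $k\geq1$, put $y_{i,k}=\psi^k((1+T)^{-i}y)$. Here and below, $i$ runs through the integers prime to $p$ with $0<i<p^k$. Then
$$y=\sum_i(1+T)^i\varphi^k(y_{i,k}),$$
and the $i$-th term is the restriction of $y$ to $i+p^k\mathbf Z_p$. Modulo any $p^m$, all the $y_{i,k}$ lie in one finitely generated $\mathbf Z_p[[T]]$-module [Co1, §II.4].

The Weil pairing and $q$ identify $W$ with its Tate dual. They give a perfect pairing $\langle\ ,\ \rangle\colon D\times D\to\mathscr E_L\frac{dT}{1+T}$. Put
$$b(x,y)=\langle\sigma_{-1}x,y\rangle,\qquad\{x,y\}=\operatorname{res}_0b(x,y).$$
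On $D=D(V)\otimes_{\mathscr E}D(M)$ we have $b=b_V\otimes h_M$, where $b_V$ is a non-degenerate sesquilinear form on $D(V)$.

The pairing $\{\ ,\ \}$ is invariant under $\varphi$, $\Gamma$ and multiplication by $(1+T)^a$ for $a\in\mathbf Z_p$. Elements with disjoint supports are orthogonal for it [Co1].

### 1.3. Iwasawa cohomology

Let $\Lambda=L\otimes\mathbf Z_p[[\Gamma/\Delta]]$, a principal ideal domain. Let $\mathscr K\supset\Lambda$ be the field obtained from $\mathscr E_L$ by substituting $\gamma-1$ for $T$. Put
$$\mathbf H=\Big(\mathbf Q_p\otimes\varprojlim_nH^1(K_n,W^\circ)\Big)^\Delta,\qquad\mathbf D=(D^{\psi=0})^\Delta.$$
By (G), $W$ has no invariants over $\bigcup K_n$, so $\mathbf H$ is torsion-free. Local duality gives a sesquilinear pairing $\langle\ ,\ \rangle_{\rm Iw}\colon\mathbf H\times\mathbf H\to\Lambda$.

**Proposition 1.1** ([CC2, §§II.1, III.3], [Co1, §VI.1], [Co2, §VIII.1]).

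1. *$\mathbf H$ is canonically isomorphic to $(D^{\psi=1})^\Delta$, whose elements are overconvergent.*
2. *$\mathbf D$ is a topological $\mathscr K$-vector space, and $1-\varphi$ induces an isomorphism $\mathscr K\otimes_\Lambda\mathbf H\to\mathbf D$.*
3. *Let $z,z'\in\mathbf H$, $y=(1-\varphi)z$ and $y'=(1-\varphi)z'$. Then $\{y,\Lambda y'\}=0$. For every continuous character $\eta\colon\Gamma/\Delta\to L^\times$, the number $\{y,(\eta(\gamma)\gamma-1)^{-1}y'\}$ is a multiple of a value of $\langle z,z'\rangle_{\rm Iw}$.*

**Corollary 1.2.** *If $\langle z,z'\rangle_{\rm Iw}=0$, then $\{y,\mathscr Ky'\}=0$.*

*Proof.* The continuous linear form $\lambda\mapsto\{y,\lambda y'\}$ on $\mathscr K$ kills $\Lambda$. It is therefore $\lambda\mapsto\operatorname{res}(f\lambda\,d\gamma)$ for some $f\in\Lambda$. It also kills $(c\gamma-1)^{-1}$ for every $c\in1+p\mathbf Z_p$. Hence $f$ has infinitely many zeros, and $f=0$. ∎

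### 1.4. The reciprocity law

Choose a basis $\omega,\omega'$ of $D_{\rm dR}(V)$ with $\omega\in\mathrm{Fil}^0$. Then $\mathbf B_{\rm dR}^+\otimes V=\mathbf B_{\rm dR}^+\omega\oplus t\mathbf B_{\rm dR}^+\omega'$. The coefficient of $\omega$ modulo $t$ defines a non-zero equivariant linear form
$$\xi\colon\mathbf C_p\otimes V\to\mathbf C_p.$$
We also write $\xi$ for $\xi\otimes1\colon\mathbf C_p\otimes W\to\mathbf C_p\otimes M$. The target equals $\mathbf C_p\otimes M_{\rm dR}$, where $M_{\rm dR}=D_{\rm dR}(M)$. All these tensor products are over $\mathbf Q_p$.

**Proposition 1.3** ([Be1, §5], [CC2, Th. IV.2.1], [Be2, Th. II.6]). *If $x\in D$ is overconvergent, then $\xi\theta_n(x)\in K_n\otimes M_{\rm dR}$ for $n\gg0$. If $z\in\mathbf H$ has image $z_n\in H^1(K_n,W)$, then for $n\gg0$*
$$\exp^*(z_n)=p^{-n}\,\omega\otimes\xi\theta_n(z).$$

For $n\ge2$, let $\eta_n(a)=\zeta_{p^n}^{\log a}$. This is a character of $\Gamma/\Delta$ of conductor $p^n$. Define a $\mathbf Q_p$-linear map $r_n\colon K_n\to K_n$ by
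$$r_n(\zeta_{p^n}^j)=\eta_n(j)\ \text{ if }p\nmid j,\qquad r_n(\zeta_{p^n}^j)=0\ \text{ if }p\mid j.$$
It is well defined because $\eta_n$ is primitive. It kills $K_{n-1}$ and satisfies $r_n\circ\sigma_a=\eta_n(a)r_n$. It preserves $\mathbf Z_p[\zeta_{p^n}]$, so $|r_n(x)|\le p|x|$.

Suppose that $n=k+s$ with $k\ge s\geq 1$. The congruence $\log(i+jp^k)\equiv\log i+jp^k/i\pmod{p^{2k}}$ gives
$$r_n(\zeta_{p^n}^i\,x)=\zeta_{p^n}^{\log i}\,\sigma_{1/i}(x)\qquad(x\in K_s,\ p\nmid i).\tag{3}$$
This is the classical stationary phase identity for Gauss sums.

Finally, define $R_n\colon H^1(K_n,W)\to\mathbf C_p\otimes M$ by
$$\omega\otimes R_n(c)=p^n(r_n\otimes1)(\exp^*c).$$
This map is $L$-linear, kills $H^1_f$, and satisfies $R_n\circ\sigma_a=\eta_n(a)R_n$. Since $\xi\theta_n(\varphi z)=\xi\theta_{n-1}(z)$ is killed by $r_n$, we have
$$R_n(z_n)=r_n\xi\theta_n((1-\varphi)z)\qquad(z\in\mathbf H,\ n\gg0).\tag{4}$$

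## 2. The dual exponential high in the cyclotomic tower

### 2.1. Direct image by the logarithm

For $y\in(D^\circ)^{\psi=0}$, put
$$\ell_k(y)=\sum_i(1+T)^{\log i}\varphi^k(\sigma_{1/i}\,y_{i,k}).$$
The limit $\ell(y)$ of this sequence is Colmez's direct image $\log_*y$ [Co1, §V.1]. We recall the convergence argument because we need its rate.

**Lemma 2.1.** *For all $m$ and $N$, and for $k\gg0$,*
$$\ell(y)-\ell_k(y)\in\big(\varphi^k(T)^N\widetilde{\mathbf A}^++p^m\widetilde{\mathbf A}\big)\otimes W^\circ.$$

*Proof.* Write $i'=i+jp^k$ with $0\le j<p$. Then $y_{i,k}=\sum_j(1+T)^j\varphi(y_{i',k+1})$, so
$$\ell_{k+1}(y)-\ell_k(y)=\sum_{i,j}(1+T)^{\log i+jp^k/i}\,\varphi^{k+1}\Big(\big((1+T)^{e_{ij}}\sigma_{1/i'}-\sigma_{1/i}\big)y_{i',k+1}\Big),$$
where $e_{ij}=p^{-k-1}(\log i'-\log i-jp^k/i)\in p^{k-1}\mathbf Z_p$.

The $y_{i',k+1}$ lie in a set that is compact for the weak topology. The arguments of $\varphi^{k+1}$ therefore tend to $0$ uniformly. For $k\gg0$ they lie in $(T^N\widetilde{\mathbf A}^++p^m\widetilde{\mathbf A})\otimes W^\circ$. It remains to sum over $k$, using that $\varphi^k(T)$ divides $\varphi^{k+1}(T)$. ∎

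We view $\mathscr E_L$ as a $\mathscr K$-algebra through $\gamma\mapsto(1+T)^p$. This identifies $\mathscr K$ with $\varphi(\mathscr E_L)$. For $z\in\mathbf H$, put $\mathfrak M(z)=\ell((1-\varphi)z)$.

**Proposition 2.2.**

1. *$\mathfrak M$ induces an isomorphism $\mathscr E_L\otimes_\Lambda\mathbf H\to D$.*
2. *If $\langle z,z'\rangle_{\rm Iw}=0$, then $b(\mathfrak M(z),\mathfrak M(z'))=0$.*

*Proof.* Direct images are continuous and compatible with composition, and the direct image by $x\mapsto ax+c$ is $(1+T)^c\sigma_a$ [Co1, §V.1]. Hence
$$\ell\circ\sigma_a=(1+T)^{\log a}\ell.$$
For the same reason, $\ell$ maps the elements supported on $1+p\mathbf Z_p$ bijectively onto those supported on $p\mathbf Z_p$, that is, onto $\varphi(D)$.

An element $y\in\mathbf D$ is the sum of the $\Delta$-translates of its restriction $y_1$ to $1+p\mathbf Z_p$, so $\ell(y)=(p-1)\ell(y_1)$. Thus $\ell\colon\mathbf D\to\varphi(D)$ is a $\mathscr K$-linear isomorphism. Since $D$ is étale, assertion 1 follows from Proposition 1.1(2).

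The logarithm maps distinct cosets of $p^k\mathbf Z_p$ in $1+p\mathbf Z_p$ to distinct cosets. The properties of $\{\ ,\ \}$ in §1.2 then give $\{\ell_k(y_1),\ell_k(y_1')\}=\{y_1,y_1'\}$. In the limit,
$$\{\ell(y),\ell(y')\}=(p-1)\{y,y'\}\qquad(y,y'\in\mathbf D).$$

Now write $b(\mathfrak M(z),\mathfrak M(z'))=\varphi(g)\frac{dT}{1+T}$. If $\langle z,z'\rangle_{\rm Iw}=0$, Corollary 1.2 gives
$$\operatorname{res}_0\Big(fg\frac{dT}{1+T}\Big)=\operatorname{res}_0\Big(\varphi(fg)\frac{dT}{1+T}\Big)=0$$
for every $f\in\mathscr E_L$. Hence $g=0$. ∎

### 2.2. Limits along the tower

Let $S$ be an increasing sequence of integers that converges in $\widehat{\mathbf Z}$. Let $\Omega$ be the ring of bounded sequences $(x_n)_{n\in S}$ in $\mathbf C_p$, modulo those tending to $0$. It is a non-zero Banach $\mathbf C_p$-algebra for the norm $\limsup|x_n|$.

On $\widetilde{\mathbf A}^+[1/[\overline T]]$, the map $x\mapsto(\theta_n(x))_n$ is a ring homomorphism to the unit ball of $\Omega$. It extends by $p$-adic continuity to $\widetilde{\mathbf A}$. We obtain a homomorphism of $\mathbf C_p$-algebras
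$$\Theta\colon\mathbf C_p\otimes_{\mathbf Q_p}\widetilde{\mathbf B}\to\Omega.$$
By (1), $\Theta(x)=(\theta_n(x))_n$ for every overconvergent $x$.

**Lemma 2.3.** *The kernel of $\Theta$ is stable under $1\otimes g$ for every $g$ in the inertia group.*

*Proof.* Let $\breve{\mathbf Q}_p\subset\widetilde{\mathbf B}$ be the completion of $\mathbf Q_p^{\rm nr}$. For $a\in\breve{\mathbf Q}_p$, the sequence $\theta_n(a)=\varphi^{-n}(a)$ converges along $S$. So $\Theta(a)$ is a constant, lying in $\mathbf C_p$.

Let $x=\sum_jc_j\otimes x_j$. Choose a basis $u_1,\dots,u_e\in\widetilde{\mathbf A}$ of the $\breve{\mathbf Q}_p$-span of the $x_j$ whose reductions $\overline u_i$ are linearly independent over $\overline{\mathbf F}_p$. The residue field of $\mathbf C_p^\flat$ is $\overline{\mathbf F}_p$, so we may arrange that the $v^\flat(\overline u_i)$ are distinct. Write $x_j=\sum_ia_{ij}u_i$ and $d_i=\sum_jc_j\Theta(a_{ij})\in\mathbf C_p$. Inertia fixes the $a_{ij}$, so
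$$\Theta(x)=\sum_id_i\Theta(u_i),\qquad\Theta((1\otimes g)x)=\sum_id_i\Theta(gu_i).$$

Suppose that the $d_i$ are not all zero. For $n\gg0$, the non-zero terms of $\sum d_i\theta_n([\overline u_i])$ have distinct valuations $v_p(d_i)+p^{-n}v^\flat(\overline u_i)$. Hence $\sum d_i\Theta([\overline u_i])$ has norm $\max|d_i|$. As $u_i\equiv[\overline u_i]\pmod p$, so does $\Theta(x)$.

Thus $\Theta(x)=0$ forces every $d_i$ to vanish, and then $\Theta((1\otimes g)x)=0$. ∎

For a linear form $\xi'\colon V\to\mathbf C_p$, let $\Theta_{\xi'}$ be the composite
$$D\subset\widetilde{\mathbf B}\otimes V\otimes M\xrightarrow{\ \xi'\ }\mathbf C_p\otimes\widetilde{\mathbf B}\otimes M\xrightarrow{\ \Theta\ }\Omega\otimes M.$$

### 2.3. An asymptotic reciprocity law

**Proposition 2.4.** *For $z\in\mathbf H$, the sequence $(R_n(z_n))_{n\in S}$ is bounded, and its class in $\Omega\otimes M$ is $\Theta_\xi(\mathfrak M(z))$.*

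*Proof.* We may assume that $y=(1-\varphi)z$ lies in $D^\circ$. Fix $m$. We write $O(\ )$ for bounds whose constant is independent of $m$ and $n$, valid for $n$ large in terms of $m$.

By §1.2, there are finitely many overconvergent $e_j\in D^\circ$ such that each $y_{i,k}$ is congruent modulo $p^m$ to some $x_{i,k}\in\sum_j\mathbf Z_p[[T]]e_j$. Choose also an overconvergent $u\equiv\ell(y)\pmod{p^m}$. Take $c$ such that $y$, $u$ and the $e_j$ lie in $\mathscr B_c\otimes W^\circ$. Then take $s$ such that $p^s\ge2c$ and $\xi\theta_s(e_j)\in K_s\otimes M_{\rm dR}$ for all $j$.

For $n\ge2s$, put $k=n-s$ and
$$y'=\sum_i(1+T)^i\varphi^k(x_{i,k}),\qquad u'=\sum_i(1+T)^{\log i}\varphi^k(\sigma_{1/i}\,x_{i,k}).$$
The elements $t_i=\xi\theta_s(x_{i,k})$ lie in $K_s\otimes M_{\rm dR}$. Since $\xi\theta_s$ is equivariant,
$$\xi\theta_n(y')=\sum_i\zeta_{p^n}^it_i,\qquad\xi\theta_n(u')=\sum_i\zeta_{p^n}^{\log i}\sigma_{1/i}(t_i).$$
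By (3), we therefore have the exact identity
$$r_n\xi\theta_n(y')=\xi\theta_n(u').\tag{5}$$

The element $\varphi^{-k}(y-y')$ lies in $(\mathscr B_c\cap p^m\widetilde{\mathbf A})\otimes W^\circ$. Applying (1) to $\theta_s$ gives
$$\xi\theta_n(y-y')=O(p^{-m/2}).$$

Next, $u'\equiv\ell_k(y)\pmod{p^m}$. Choose $N$ with $|\zeta_{p^s}-1|^N\le p^{-m}$. By Lemma 2.1, for $n\gg0$,
$$\varphi^{-k}(u-u')\in\big(T^N\widetilde{\mathbf A}^++(\mathscr B_c\cap p^m\widetilde{\mathbf A})\big)\otimes W^\circ.$$
Hence $\xi\theta_n(u-u')=O(p^{-m/2})$ as well.

The $r_n$ are uniformly bounded, so (4) and (5) give
$$R_n(z_n)=\xi\theta_n(u)+O(p^{-m/2}).$$
The sequence $(\xi\theta_n(u))_n$ is bounded and has class $\Theta_\xi(u)$. This class differs from $\Theta_\xi(\ell(y))$ by $O(p^{-m})$. Letting $m$ tend to infinity proves the proposition. ∎

### 2.4. Moving the Hodge–Tate form

Fix an embedding $\tau\colon L\to\mathbf C_p$. A superscript $\tau$ denotes composition with $\Omega\otimes M\to\Omega\otimes_{L,\tau}M$, or with the analogous map for $\mathbf C_p$. The maps $\tau$ and $\Theta$ make $\Omega$ an $\mathscr E_L$-algebra.

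Choose a basis $f_0,f_1$ of $D(V)$. Define $\mathscr E_L$-linear maps $X_0,X_1\colon D\to D(M)$ by
$$x=f_0\otimes X_0(x)+f_1\otimes X_1(x).$$

**Proposition 2.5.** *Let $x_1,\dots,x_r\in D$ satisfy $\Theta^\tau_\xi(x_1)\wedge\dots\wedge\Theta^\tau_\xi(x_r)=0$. Then the vectors $X_0(x_i)+Y X_1(x_i)$ are linearly dependent over the rational function field $\mathscr E_L(Y)$.*

*Proof.* Let $J$ be the subgroup of $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p^{\rm ab})$ acting trivially on $M$. It has finite index in the closure of the commutator subgroup of $G_{\mathbf Q_p}$. By (G), its image is Zariski dense in $\mathrm{SL}(V)$.

The function
$$P(\xi')=\Theta^\tau_{\xi'}(x_1)\wedge\dots\wedge\Theta^\tau_{\xi'}(x_r)$$
is a polynomial on $\mathrm{Hom}(V,\mathbf C_p)$ with coefficients in $\Omega\otimes_{L,\tau}\bigwedge^r_LM$. We have $P(\xi')=\Theta(\widetilde P(\xi'))$, where $\widetilde P(\xi')$ is the same exterior product formed over $\mathbf C_p\otimes\widetilde{\mathbf B}$.

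An element $g\in J$ fixes each $x_i$ and acts trivially on $M$. Therefore
$$(1\otimes g)\widetilde P(\xi)=\widetilde P(\xi\circ g^{-1}).$$
By Lemma 2.3, $P$ vanishes on the $J$-orbit of $\xi$. This orbit is Zariski dense, so $P$ is the zero polynomial.

We may therefore evaluate $P$ at any linear form $V\to\Omega[Y]$. By (2),
$$\Omega\otimes V=\Omega\otimes_{\mathscr E}D(V),\qquad\Omega\otimes_{L,\tau}M=\Omega\otimes_{\mathscr E_L}D(M).$$
Take the form with $f_0\mapsto1$ and $f_1\mapsto Y$. We find that $\bigwedge_i(X_0(x_i)+YX_1(x_i))$ vanishes after extending scalars from $\mathscr E_L$ to $\Omega$. As $\mathscr E_L$ is a field and $\Omega\neq0$, it already vanishes over $\mathscr E_L$. ∎

### 2.5. The local theorem

**Theorem 2.6.** *Suppose that $M$ is anisotropic. Let $z_1,\dots,z_r\in\mathbf H$ be linearly independent over $\Lambda$, with $\langle z_i,z_j\rangle_{\rm Iw}=0$ for all $i,j$. Then, for every $\tau$ and all $n\gg0$, the vectors $R_n^\tau(z_{1,n}),\dots,R_n^\tau(z_{r,n})$ are linearly independent over $\mathbf C_p$.*

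*Proof.* Suppose that they are dependent for infinitely many $n$. Choose a sequence $S$ of such $n$ that converges in $\widehat{\mathbf Z}$.

Let $Z\subset D$ be the $\mathscr E_L$-span of the $\mathfrak M(z_i)$. By Proposition 2.2, $Z$ has dimension $r$ and $b(Z,Z)=0$. By Propositions 2.4 and 2.5, $X_0+YX_1$ is not injective on $Z\otimes\mathscr E_L(Y)$.

We now use Kronecker's argument for singular pencils. Choose a kernel vector $w_0+w_1Y+\dots+w_eY^e$ with $w_j\in Z$ and $w_0\ne0$. Then
$$X_0(w_0)=0,\qquad X_0(w_j)=-X_1(w_{j-1})\quad(1\le j\le e),\qquad X_1(w_e)=0.$$
Let $Z'$ be the span of the $w_j$, and let $U=X_0(Z')$. These relations show that $X_1(Z')\subset U$ and $\dim U<\dim Z'$. In particular $Z'\subset D(V)\otimes U$.

Since $M$ is anisotropic, $h_M$ is non-degenerate on $U$. So $b=b_V\otimes h_M$ is non-degenerate on $D(V)\otimes U$, which has dimension $2\dim U$. Its totally isotropic subspace $Z'$ then has dimension at most $\dim U$. This is a contradiction. ∎

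## 3. Mazur's conjecture

### 3.1. Proof of Theorem A

Put $\mathscr P_n=(E(\overline{\mathbf Q})\otimes M)^{G_{\mathbf Q_n}}$. These spaces are finite-dimensional by the Mordell–Weil theorem. We must show that $\mathscr P_n=\mathscr P_{n-1}$ for $n\gg0$. Suppose that this fails for infinitely many $n$.

Over a finite extension of $\mathbf Q_p$, only torsion points of $E$ have zero $p$-adic Kummer class. The local Kummer map therefore embeds the $\mathbf Q$-vector space $\mathscr P_n$ equivariantly in
$$\bigoplus_LH^1_f(K_n,W_L),\qquad W_L=V\otimes_{\mathbf Q_p}(L\otimes_kM).$$

If $\mathscr P_n\neq\mathscr P_{n-1}$, the image is not fixed by $\mathrm{Gal}(\mathbf Q_n/\mathbf Q_{n-1})$. All faithful characters of $\mathrm{Gal}(\mathbf Q_n/\mathbf Q)$ are conjugate to $\eta_n$ over $\mathbf Q_p$. So for some $L$ and some $\tau\colon L\to\mathbf C_p$, an element $Q_n\in\mathscr P_n$ has non-zero image in
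$$H^1(K_n,W_L)^\Delta\otimes_{\Lambda,\,\tau\otimes\eta_n}\mathbf C_p.\tag{6}$$
There are finitely many pairs $(L,\tau)$, so one of them occurs for infinitely many $n$. Fix it and write $W=W_L$.

Let $\Sigma$ be a finite set of places containing $p$, $\infty$ and the primes where $W$ ramifies. Let $\mathbf H^i_\Sigma$ be the $\Delta$-invariant part of the cyclotomic Iwasawa cohomology of $W$ over $\mathbf Q$, with ramification restricted to $\Sigma$. These are finitely generated $\Lambda$-modules. The image of $\mathbf H^1_\Sigma$ in $\mathbf H$ is free. Let $z_1,\dots,z_r$ be a basis of it.

The local Iwasawa pairings of two global classes sum to zero. At a prime different from $p$, the local Iwasawa cohomology is $\Lambda$-torsion, so its contribution vanishes. Hence $\langle z_i,z_j\rangle_{\rm Iw}=0$ for all $i,j$.

Let $\mathfrak P_n\subset\Lambda$ be the kernel of $\tau\otimes\eta_n$. The cokernel of the specialization map
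$$\mathbf H^1_\Sigma\to H^1(G_{\mathbf Q,\Sigma},W\otimes_L\Lambda/\mathfrak P_n)$$
is $\mathbf H^2_\Sigma[\mathfrak P_n]$, which vanishes for $n\gg0$. The image of $Q_n$ in (6) is then $\sum c_iz_{i,n}$, with $c_i\in\mathbf C_p$ not all zero.

The map $R_n^\tau$ factors through (6) and kills $H^1_f$. Thus $\sum c_iR_n^\tau(z_{i,n})=0$ for infinitely many $n$. This contradicts Theorem 2.6. ∎

### 3.2. Proof of Theorem B

**Lemma 3.1.** *Let $(M,q)$ be as in §0.1.1. If $\dim M=1$, then $M$ is anisotropic. If $\dim M=2$ and $\det M$ is the character attached to $\sqrt d$, with $d$ a non-zero integer, then $M$ is anisotropic provided that $-d'\det q$ is not a square in $L$.*

*Proof.* The first assertion is clear. For the second, recall that a hermitian plane is isotropic only if minus its determinant is a norm $\lambda\,\sigma_{-1}(\lambda)$.

The determinant of $h_M$ is computed on $D(\det M)$. Let $e$ be a basis of $\det M$.

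* If $v_p(d)$ is even, $\sqrt{d'}\otimes e$ is a basis of $D(\det M)$ fixed by $\Gamma$.
* If $v_p(d)$ is odd, put $\varepsilon=(-1)^{(p-1)/2}$. Then $\sqrt{\varepsilon d'}\otimes e$ is a basis on which $\sigma_{-1}$ acts by $\varepsilon$.

In both cases $\det h_M=d'\det q$ modulo norms.

It remains to show that a norm $c=\lambda\,\sigma_{-1}(\lambda)$ lying in $L^\times$ is a square in $L$. After scaling $\lambda$ by an element of $L^\times$, we may assume that $\lambda$ and $c$ are units. The reduction $\overline\lambda$ is a Laurent series in $T$ of valuation $0$, and $\overline c=\overline\lambda(0)^2$. Since $p$ is odd, $c$ is a square. ∎

Consider case 3 of Theorem B. Every irreducible rational representation of $P\rtimes\{\pm1\}$ is either one-dimensional or of the form $M=\mathbf Q(\zeta)$ with $\zeta\neq\pm1$. In the latter case $P$ acts through the powers of $\zeta$ and $-1$ acts by complex conjugation.

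View such an $M$ as a plane over $k=\mathbf Q(\zeta+\zeta^{-1})$, equipped with the norm form $q$. Then $\det M$ is attached to $\sqrt d$, and $-\det q=(\zeta-\zeta^{-1})^2$ modulo squares. Lemma 3.1 and Theorem A show that $E(F\mathbf Q_\infty)$ has finite rank.

Case 1 is a special case of case 3. Indeed, if $\zeta\ne1$ has $p$-power order, then $(\zeta-\zeta^{-1})^2$ is a uniformizer of $\mathbf Q_p(\zeta+\zeta^{-1})$.

In case 2, the permutation representation attached to $F$ is $\mathbf Q\oplus M$. Here $\det q=3$ and $\det M$ is attached to $\sqrt d$. The same two results give finiteness of the rank.

Finally, the torsion subgroup of $E(F\mathbf Q_\infty)$ is finite [Ri], say of order $t$. Choose $n$ such that $E(F\mathbf Q_n)$ has maximal rank. For $Q\in E(F\mathbf Q_\infty)$ and $\sigma\in\mathrm{Gal}(F\mathbf Q_\infty/F\mathbf Q_n)$, the point $\sigma Q-Q$ is torsion. Hence $tQ\in E(F\mathbf Q_n)$, and $E(F\mathbf Q_\infty)$ is finitely generated. ∎

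### 3.3. Curves satisfying (G)

We check the two cases listed in §0.1.1. In both, the reduction is potentially supersingular. Suppose that (G) fails. By [Se], an open subgroup of $G_{\mathbf Q_p}$ of index at most $2$ then commutes with an endomorphism $u$ of $V$ that generates a quadratic field.

In the first case, inertia acts on the potentially crystalline module of $V$ through a group of order $3$ or $6$. An element of order $3$ acts as an automorphism $\alpha$ of order $3$ of the good reduction of $E$ [ST]. The endomorphism $u$ commutes with $\alpha$, so the two have the same eigenlines. Since $u$ preserves the Hodge filtration, so does $\alpha$. By [BO, Th. 3.15], a non-zero multiple of $\alpha$ lifts to an endomorphism of $E$. Thus $E$ has complex multiplication, contrary to the hypothesis.

In the second case, $u$ cannot commute with all of $G_{\mathbf Q_p}$, since it would preserve the $\mathbf Q_p$-line $\mathrm{Fil}^0D_{\rm dR}(V)$. So $V\cong V\otimes\chi$ for a non-trivial quadratic character $\chi$. As $V$ is crystalline, $\chi$ is unramified. This gives $a_3=-a_3$, contrary to the hypothesis.
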